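# Dilution and Néel Order in the Spin-S Heisenberg Antiferromagnet on the Square Lattice: a Proof for Large Spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of the randomly site-diluted Heisenberg antiferromagnet on the square lattice has Néel order at every impurity concentration below the percolation threshold $\delta_p$, provided the spin $S$ is large enough. The critical concentration satisfies $\delta_p-e^{-c\sqrt S}\le\delta_c(S)\le\delta_p$. At fixed concentration the staggered magnetization equals $S$ times the density of the infinite cluster, up to a relative error $O(\log^2S/S)$. The proof uses no external field, no reflection positivity and no numerical input. It does not cover $S=1/2$.

## I. Introduction

This article proves that a quantum antiferromagnet on the square lattice stays ordered when a finite fraction $\delta$ of its spins is removed at random. The classical ground state is ordered exactly when the remaining sites percolate, that is, for $\delta<\delta_p\approx0.41$. Behre and Miyashita [1] asked whether quantum fluctuations lower this value, and their simulations for $S=1/2$ suggested $\delta_c\approx0.345$. Larger simulations [2,3] and neutron scattering [4] later pointed to $\delta_c=\delta_p$, which is now the accepted picture.

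Much less has been proved. Reflection positivity gives order on the pure lattice for $S\ge1$ [5–7] and, with a recent computer-assisted argument, for $S=1/2$ [8]. Random vacancies destroy reflection positivity. Mishra and Senthilkumar [9] have removed the need for translation invariance when the couplings are nearly uniform, in three or more dimensions, but their stated results do not include vacancies. Order on percolation clusters is known for the classical XY model [10]. We know of no proof of Néel order in the diluted quantum model for any $S$ and any $\delta>0$.

We show that, for all sufficiently large $S$,

$$\delta_p-e^{-c\sqrt S}\le\delta_c(S)\le\delta_p .\tag{1}$$

The quantum disordered region proposed in [1] is therefore at most exponentially narrow in $\sqrt S$. We also determine the order parameter of [1] to leading order in $S$.

The closest method is that of OpenAI's proof of order in the pure quantum ferromagnet [11]. From it we take the pinning of loops, the downward induction on pins with sparse test sets, and the combined use of stable polynomials and a determinant identity. Three ingredients are added here:

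- The antiferromagnet is written as a model of circuits on a directed graph, where pinning a whole spin costs only a factor polynomial in $S$.
- A Gaussian bound valid on every such graph replaces the infrared bound and gives order in the zero-field state.
- A multiscale estimate based on medians copes with vacancies, which extend through all of imaginary time.

Section II states the theorem and proves the Gaussian bound. Section III bounds the stiffness of the diluted lattice, and Section IV deduces long range order. Section V discusses what remains open.

## II. Method

On the $L\times L$ torus with $L$ even, let

$$\mathcal H=J\sum_{\langle x,y\rangle}\varepsilon_x\varepsilon_y\,\vec S_x\cdot\vec S_y,\qquad J>0 .$$

The $\varepsilon_x$ are independent, equal to $0$ with probability $\delta$ and to $1$ otherwise. We write $\langle\cdot\rangle$ for the limit $\beta\to\infty$ of the Gibbs state and a bar for the average over $\varepsilon$. The order parameter, normalized like $(m^\dagger)^2$ in [1], is

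$$m_L^2=\frac3{L^4}\,\overline{\Big\langle\Big(\sum_x(-1)^x\varepsilon_xS^z_x\Big)^2\Big\rangle}.$$

Let $\theta$ be the probability that a given site of $\mathbb Z^2$ lies in an infinite occupied cluster. Let $\delta_c(S)$ be the supremum of those $d$ for which $\liminf_L m_L^2>0$ for all $\delta<d$. The letters $c,C$ denote positive absolute constants.

**Theorem.** *There are absolute constants $C_0,C$ such that, if $\Delta=\delta_p-\delta>0$ and $S\ge C_0\log^2(1/\Delta)$, then*

$$S(S+1)\theta^2\Big[1-\frac{C\log S\,\log(S/\Delta)}{S}\Big]\le\liminf_{L\to\infty}m_L^2\le\limsup_{L\to\infty}m_L^2\le S(S+1)\theta^2,$$

*and the bracket is at least $1/2$. The upper bound holds for all $S$ and $\delta$.*

Equation (1) follows at once. Since $\delta_p\le1/2$, taking $C_0$ large also makes $S$ large.

**Loops and circuits.** Put $n=2S$ and write each spin as the symmetric part of $n$ spins $1/2$, called lines. The projector on this part is the average over permutations of the lines. It commutes with $\mathcal H$, so we may insert it at every multiple of the time step

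$$\tau=\frac{2\lambda}{nJ},\qquad\lambda=10^{-3}.$$

We take $\beta$ to be a large multiple of $\tau$ and measure time in units of $\tau$.

Rotating one sublattice by $\pi$ turns $-\vec s\cdot\vec s\,'$ into $\frac12\sum_{i,j}|ii\rangle\langle jj|-\frac14$. The Poisson expansion of $e^{-\beta\mathcal H}$ then gives the loop representation of [12]. Each pair of lines at neighbouring occupied sites carries a Poisson process of bars, with mean $\lambda/n$ per step. A bar joins the two lines just below it, and also the two just above it. Bars and permutations produce closed loops, and a configuration is weighted by $2^{\#\text{loops}}$. Each loop is coloured red or blue by a fair coin, and the colour gives the value of $(-1)^xs^z$ along it.

Orient the lines upward on even sites and downward on odd sites. This orients every loop. Given the vacancies and the bars, define a directed multigraph $G$. Its vertices are the points $(x,t)$ with $x$ occupied and $t$ an integer time. Its edges are the pieces of loops between successive vertices. Every vertex has $n$ incoming and $n$ outgoing edges. We write $e^-$ and $e^+$ for the tail and head of an edge $e$.

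The permutations form a *gluing*: at each vertex, a bijection from incoming to outgoing edges. A gluing splits $G$ into circuits, and given $G$ its weight is $2^{\#\text{circuits}}$. Let $r_v$ be the number of red edges leaving $v$, and put $Y_x=r_{(x,0)}-S$. For occupied $x,y$,

$$(-1)^{x+y}\langle S^z_xS^z_y\rangle_\beta=E[Y_xY_y].\tag{2}$$

The right side is nonnegative even when conditioned on all the loops, because distinct loops have independent colours.

**Pins.** For the rest of this section $G$ is any finite directed multigraph with all in-degrees and out-degrees equal to $n$. Let $P$ be a set of vertices, called pins. A circuit is *free* if it avoids $P$, and $c_P$ is the number of free circuits. Let $Z_P$ be the average of $2^{c_P}$ over all gluings, and let $\mu_P$ be the law with density $2^{c_P}/Z_P$, with expectation $E_P$. Free circuits are coloured by fair coins, and the others are blue. The physical law is $\mu_\emptyset$.

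Cut the circuits that meet $P$ at each visit to $P$. This gives *trails* $u\to v$ between pins. Exactly $n$ trails start, and $n$ end, at each pin. Let $\Omega$ be the set of edges on trails. For functions $f$ on the vertices and $p$ on $P$, define

$$\mathcal E(f)=\sum_{e\in\Omega}\big(f(e^+)-f(e^-)\big)^2,\qquad \mathcal D_P(p)=E_P\min_{f|_P=p}\mathcal E(f).$$

We call $\mathcal D_P$ the stiffness. The next lemma adapts the determinant argument of [11,13] and is related to the BEST theorem on Eulerian circuits.

**Lemma 1.** *For $P\ne\emptyset$, $\;E_P\sum_{u\to v}(p_u-p_v)^2\ge\mathcal D_P(p)$.*

*Proof.* Condition on the free circuits, and hence on $\Omega$. At each vertex, $\Omega$ has equally many incoming and outgoing edges, say $d_v$. Outside $P$, the gluings of $\Omega$ are independent uniform bijections, conditioned on the event $\mathcal N$ that they create no free circuit.

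Index matrices by $\Omega$. Put $A(e,e')=1$ if $e^+\notin P$ and $e$ is glued to $e'$, and $A(e,e')=0$ otherwise. Let $\bar A$ be the mean of $A$ before conditioning on $\mathcal N$. Up to the ordering of rows and columns, $A$ consists of independent permutation blocks, and $\bar A$ of constant blocks with entries $1/d_v$. Every minor of order at least two of a uniform permutation matrix has mean zero, as one sees by exchanging two rows. So every minor of $A$ has as its mean the corresponding minor of $\bar A$. By multilinearity the same holds for $I-A$ and $I-\bar A$.

Put $y(e)=p(e^+)$ if $e^+\in P$, and $y(e)=0$ otherwise. We have $\det(I-zA)=\prod(1-z^{\text{length}})$, with the product over free circuits. Expanding $(I-zA)^{-1}y$ in powers of $z$ and letting $z\to1$ gives

$$\det(I-A)=1_{\mathcal N},\qquad[\operatorname{adj}(I-A)\,y](e)=1_{\mathcal N}\;p(\text{end of the trail through }e).$$

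Take means and divide. Given $\mathcal N$, the expected value of $p$ at the end of the trail through $e$ is $[(I-\bar A)^{-1}y](e)$. It therefore equals $f(e^+)$, where $f=p$ on $P$, and at any other vertex of $\Omega$ the value of $f$ is its average over the heads of the outgoing edges in $\Omega$.

Since $\sum_{u\to v}p_u^2=\sum_{u\to v}p_v^2$, the conditional mean of $\sum_{u\to v}(p_u-p_v)^2$ is

$$2\sum_{e^-\in P}f(e^-)\big(f(e^-)-f(e^+)\big)=2\sum_{e\in\Omega}f(e^-)\big(f(e^-)-f(e^+)\big)=\mathcal E(f).$$

The first equality uses the averaging property, and the second the equality of in-degrees and out-degrees. ∎

A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. For polynomials of degree at most one in each variable, the following standard operations preserve stability or give the zero polynomial (see [14] for background):

- Averaging over all permutations of a subset of the variables, by the Grace–Walsh–Szegő theorem.
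- Setting a variable to zero, by Hurwitz's theorem.
- Applying $\partial_i+\partial_j$. Indeed $\operatorname{Im}(\partial_iF/F)\le0$ for stable $F$, and the open mapping theorem applies to $(\partial_i+\partial_j)F/F$.

**Lemma 2.** *For $P\neq\emptyset$ and $p:P\to[0,1]$,*

$$E_P\prod_{u\to v}(1+p_u-p_v)\le e^{-\mathcal D_P(p)/4}.$$

*Proof.* Start from the stable polynomial $\prod_e(z_e+z'_e)$, the product being over all edges of $G$. To glue $e$ to $e'$, apply $\partial/\partial z'_e+\partial/\partial z_{e'}$ and set these two variables to zero. This turns $(z+z'_e)(z_{e'}+z')$ into $z+z'$. It turns $z_{e'}+z'_e$ into $2$, the weight of a closed circuit.

At each vertex outside $P$, first average over permutations of the incoming variables $z'_e$, and then glue according to a fixed bijection. This averages over all gluings. The result is

$$Z_P\,E_P\prod_{\text{trails}}\big(z_{\text{first edge}}+z'_{\text{last edge}}\big),$$

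which is nonzero and hence stable.

Substitute $z_e=t/2+p(e^-)$ and $z'_e=t/2-p(e^+)$. The resulting real polynomial has only real roots, so

$$E_P\prod_{u\to v}(t+p_u-p_v)=\prod_i(t+\xi_i),\qquad\xi_i\in\mathbb R .$$

The left side does not vanish for real $|t|>1$, so $|\xi_i|\le1$. In every configuration $\sum_{u\to v}(p_u-p_v)=0$. Comparing the two subleading coefficients therefore gives

$$\sum_i\xi_i=0,\qquad\sum_i\xi_i^2=E_P\sum_{u\to v}(p_u-p_v)^2 .$$

Set $t=1$, use $1+\xi\le e^{\xi-\xi^2/4}$ on $[-1,1]$, and apply Lemma 1. ∎

**Lemma 3 (Gaussian bound).** *Let $B\neq\emptyset$ be disjoint from $P$, where $P$ may be empty. Let $p_v\in\{0,1/n,\dots,1\}$ on $B$ and $p=0$ on $P$. Then*

$$\mu_P\big(r_v=np_v\text{ for all }v\in B\big)\le(n+1)^{|B|}\,e^{-\mathcal D_{P\cup B}(p)/4}.\tag{3}$$

*Moreover, under $\mu_\emptyset$ each $r_v$ is uniform on $\{0,\dots,n\}$.*

*Proof.* Under $\mu_P$ all allowed pairs of a gluing and a colouring are equally likely. Fix the gluing outside $P\cup B$ and consider the trails for the pin set $P\cup B$. Let $N$ be the number of ways to choose red trails so that $np_v$ of them start, and $np_v$ end, at each $v\in P\cup B$.

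A uniform gluing at $v\in B$ respects such a choice with probability $\binom n{np_v}^{-1}$. The circuits avoiding $P\cup B$ can be coloured in $2^{c_{P\cup B}}$ ways. So the left side of (3) equals

$$\frac{Z_{P\cup B}}{Z_P}\;E_{P\cup B}[N]\;\prod_{v\in B}\binom n{np_v}^{-1}.\tag{4}$$

Expand $\prod_{u\to v}\big(p_u+(1-p_v)\big)$, taking $p_u$ for red trails and $1-p_v$ for blue ones. All terms are nonnegative, so

$$N\prod_{v\in B}p_v^{\,np_v}(1-p_v)^{n-np_v}\le\prod_{u\to v}(1+p_u-p_v).$$

The largest of the $n+1$ binomial probabilities satisfies $\binom n{np}p^{np}(1-p)^{n-np}\ge1/(n+1)$. Together with $Z_{P\cup B}\le Z_P$ and Lemma 2, this gives (3).

For $P=\emptyset$ and $B=\{v\}$ we have $N=\binom n{np_v}$, so (4) does not depend on $p_v$. ∎

## III. Concentration Dependence of the Stiffness

We now bound $\mathcal D_P$ from below on the diluted lattice. We use one result on near-critical site percolation on $\mathbb Z^2$ [15]. There is an absolute $\alpha\ge1$ such that, for $0<\Delta\le\delta_p$, a given site is joined to distance $r$ by a path of vacant sites, with diagonal steps allowed, with probability at most

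$$\Delta^{-\alpha}\exp(-\Delta^\alpha r).\tag{5}$$

This combines exponential decay beyond the characteristic length with the power-law bound on that length.

Let $w$ be the power of two with $(S/\Delta)^\alpha\le w<2(S/\Delta)^\alpha$. Put $T=w^3$ and $M=1000$. Then $w\ge S$, and $\log^2w/S$ is as small as we wish when $C_0$ is large. Define $K$ by $w^2\le LM^{-K}<Mw^2$, so that $K\to\infty$ with $L$. We assume $\beta/\tau>TM^K$.

**Regular vertices.** Call $(x,t)$ *regular* if the following hold during the step from $t$ to $t+1$:

1. Each bond from $x$ to an occupied neighbour carries at least $0.4\lambda n$ bars.
2. At $x$ and at each occupied neighbour, at most $0.1\lambda n$ bars touch lines of that site that carry two or more bars.
3. At most $n/2$ bars touch $x$.

A line without bars gives an edge of $G$ between $(x,t)$ and $(x,t+1)$. A bar that is alone on both of its lines gives an edge between $(x,t)$ and $(y,t)$. With $a=\lambda/15$, a regular vertex is thus joined by at least $3an$ edges to $(x,t+1)$, and to $(y,t)$ for each occupied neighbour $y$.

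Adding a bar changes the number of loops by at most one. By the comparison theorem for point processes [16], the bars in any region, given those outside, lie stochastically between the Poisson processes of half and of twice the original rate.

Each of the three conditions is monotone in the bars. Under the relevant comparison process, each concerns a sum of $n$ independent variables with exponential moments. The three means are $0.5\lambda n$, at most $(8\lambda)^2n=0.064\lambda n$, and at most $8\lambda n$. By the Chernoff bound, a vertex is irregular with probability at most $Ce^{-cn}$. This holds conditionally on the vacancies and on all bars not involved in conditions 1–3.

**Blocks and cubes.** Cut $\{1,\dots,L\}$ into $wM^K$ intervals of lengths between $w$ and $Mw$. They define horizontal and vertical *bands*. Grouping $w$ consecutive bands in each direction gives an $M^K\times M^K$ array of *blocks*. Let $b^*$ be the rectangle formed by the block $b$ and the blocks touching it, ignoring the periodic identification.

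Call $b$ *open* if each of its $2w$ bands contains an occupied path crossing $b^*$ lengthwise, and *closed* otherwise. A band without such a crossing is cut by a vacant path. By (5), $b$ is closed with probability at most $Cw^4e^{-S}$.

In an open block, choose one crossing in each band by a fixed rule. Each has at most $3M^2T$ sites, and every horizontal one meets every vertical one. Let $\Gamma_b$ be the set of sites joined to these crossings by an occupied path in $b^*$ of length at most $T$. Then:

- $\Gamma_b$ is connected and has at least $T$ sites.
- Its internal diameter is at most $CT$.
- The sets $\Gamma_b$ of two open blocks sharing a side intersect.

Blocks are the *squares* of level $0$. A *cube* of level $0$ is a product $b\times I$, where $I=\{jT,\dots,(j+1)T-1\}$ and $0\le j<M^K$. For $k<K$, a square of level $k+1$ consists of $M^2$ squares of level $k$, its children. Likewise, a cube of level $k+1$ has $M^3$ children.

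The cube $b\times I$ is *flawed* if $b^*\times I$ contains an irregular vertex. A larger square is closed if at least two of its children are closed. A larger cube is flawed if at least two of its children are flawed.

A cube is *active* if neither it nor any cube containing it is flawed or lies over a closed square of its own level. An active cube has at most $M+1$ inactive children: one column in the time direction and one further child. The *territory* of an active cube $b\times I$ is $\Gamma_b\times I$. A vertex lies in at most nine territories.

Let $W$ be the set of sites $x$ such that, for the block $b$ containing $x$, the cube $b\times\{0,\dots,T-1\}$ is active and $x\in\Gamma_b$.

**Lemma 4.** *Averaged over vacancies and bars, $E|W|\ge\theta L^2(1-C/S)$.*

*Proof.* A closed square of level $k$ contains a binary tree of closed squares with $2^k$ blocks as leaves. There are at most $M^{6\cdot2^k}$ such trees, and the same is true for flawed cubes. Suppose any $j$ given cells of level $0$ are all closed, or all flawed, with probability at most $\gamma^j$. Then a cell of level $k$ is so with probability at most $(M^6\gamma)^{2^k}$.

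Among $j$ blocks, at least $j/9$ have disjoint rectangles $b^*$. So for closed blocks we may take $\gamma=(Cw^4e^{-S})^{1/9}$. The bars that decide whether a cube is flawed lie in a region meeting at most 48 other such regions. So for flawed cubes we may take $\gamma=(Cw^7e^{-cn})^{1/49}$, conditionally on the vacancies.

Summing over $k$, a given site lies in some closed square with probability at most $1/S$. Given the vacancies, a given point lies in some flawed cube with probability at most $1/S$.

All but a fraction $4M/w$ of the sites avoid the outermost bands of their block. For such a site $x$, consider the rectangle of $3\times3$ bands centred on its own. With probability at least $\theta$, an occupied path joins $x$ to the rim of this rectangle. That path crosses a band from side to side and has length at most $9M^2w^2\le T$. Hence $x\in\Gamma_b$ if $b$ is open.

This event and the event that $x$ lies in no closed square are both increasing in $\varepsilon$. The Harris inequality [17] completes the proof. ∎

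**An energy estimate.** Now fix $G$, a pin set $P$ and a gluing. A vertex is *depleted* if at least $an$ of its outgoing edges lie on free circuits. An active cube of level $0$ is *bad* if its territory contains a depleted vertex. A larger active cube is bad if at least two of its active children are bad. An active cube that is not bad is *good*.

An active cube of level $0$ is *clear* if, in every larger cube containing it, all active children are good.

A set of at most $2^K$ vertices is *sparse* if its vertices can be assigned to active cubes of level $0$ so that:

- each vertex lies in the territory of its cube;
- at most $4^k$ vertices are assigned inside any cube of level $k$.

We fix an assignment for each sparse set, and call a vertex clear if its cube is clear.

**Lemma 5.** *There is an absolute $C_1$ such that for every $f$ one can find a number $g$ with*

$$\sum_{v\in B,\ v\text{ clear}}\big(f(v)-g\big)^2\le\frac{C_1\log w}{n}\,\mathcal E(f)\qquad\text{for all sparse }B.$$

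*Proof.* For a good cube $Q$ of level $0$, let $D_Q$ be the sum over its territory of

$$\big(f(x,t+1)-f(x,t)\big)^2+\sum_y\big(f(y,t)-f(x,t)\big)^2,$$

where $y$ runs over the occupied neighbours of $x$. Put $D_Q=0$ for the other cubes of level $0$, and extend $D$ additively to larger cubes.

Here $(x,t)$ is regular, and fewer than $2an$ of its edges lie outside $\Omega$. Each pair of vertices in the sum is therefore joined by at least $an$ edges of $\Omega$. For the cube of level $K$ this gives

$$D_{\rm top}\le\frac{18}{an}\,\mathcal E(f).\tag{6}$$

*Step 1: level $0$.* Write $f[\Gamma,I]$ for the mean of $f$ on $\Gamma\times I$. The Cauchy–Schwarz inequality gives two bounds.

- If every site of $\Gamma$ is joined to every site of $\Gamma'$ by a path of length at most $d$, then $(f[\Gamma,I]-f[\Gamma',I])^2$ is at most $d/|I|$ times the sum of squared differences over the bonds used and the times in $I$.
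- If $I$ and $I'$ lie in an interval of $d$ times, then $(f[\Gamma,I]-f[\Gamma,I'])^2$ is at most $d/|\Gamma|$ times the sum of squared time differences over $\Gamma$ and that interval.

For a good cube $Q=b\times I$ put $g(Q)=f[\Gamma_b,I]$. By the properties of $\Gamma_b$, good cubes sharing a face satisfy the case $k=0$ of

$$\big(g(Q)-g(Q')\big)^2\le R_k\,(D_Q+D_{Q'}),\tag{7}$$

with an absolute constant $R_0$.

Next let $(x,t)$ lie in the territory of $Q$. List sites $x_1=x,x_2,\dots,x_T$ of $\Gamma_b$ so that every initial segment is connected. Choose consecutive times $t_1=t,\dots,t_{T/2}$ in $I$, running forward or backward. Let $\Lambda_j$ and $I_j$ consist of the $x_i$ and the $t_i$ with $2^j\le i<2^{j+1}$, for $0\le j\le h$, where $2^{h+1}=T/2$. Pass through the means over

$$(\Lambda_0,I_0),\ (\Lambda_1,I_0),\ (\Lambda_1,I_1),\ \dots,\ (\Lambda_h,I_h),\ (\Gamma_b,I_h),\ (\Gamma_b,I).$$

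At each step the prefactor in the relevant bound is at most $C$. The spatial steps use disjoint sets of times. The time steps, apart from the last, use disjoint sets of sites. So the squared increments sum to at most $CD_Q$. There are $O(\log w)$ steps, and hence

$$\big(f(x,t)-g(Q)\big)^2\le C\log w\;D_Q.\tag{8}$$

*Step 2: higher levels.* For a larger good cube, let $g(Q)$ be a median of $g$ over its good children, chosen among their values. We show that (7) holds at level $k$ with $R_k=8^{-k}R_0$.

Let $Q,Q'$ be good cubes of level $k+1$ sharing a face, with $g(Q)\ge g(Q')$. Choose children $U\subset Q$ and $U'\subset Q'$ uniformly and independently. Join them by the path that changes the three coordinates in turn. It has at most $4M$ steps, and it visits any given child with probability at most $3/M^2$.

Each of $Q,Q'$ has at most $M+2$ children that are not good. So with probability at least

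$$\frac14\Big(1-\frac{M+2}{M^3}\Big)^2-\frac{6(M+2)}{M^2}\ge\frac15,$$

the whole path is good, $g(U)\ge g(Q)$ and $g(U')\le g(Q')$. On this event, (7) at level $k$ gives

$$\big(g(Q)-g(Q')\big)^2\le8MR_k\sum_{U''\in\text{path}}D_{U''}.$$

Averaging gives (7) at level $k+1$ with constant $120R_k/M\le R_k/8$.

*Step 3: summation.* Let $v\in B$ be clear, and let $Q_0\subset\dots\subset Q_K$ be its cube and the cubes containing it. All of them are good.

The active children of $Q_{k+1}$ are connected through faces. Indeed, an $M\times M$ grid with at most one site removed is connected, and its product with a path stays connected when one more point is removed. So $Q_k$ is joined to the median child by a simple path of good children, and

$$\big(g(Q_k)-g(Q_{k+1})\big)^2\le2M^3R_k\,D_{Q_{k+1}}.$$

At most $4^{k+1}$ vertices of $B$ share the cube $Q_{k+1}$. Put $g=g(Q_K)$. By (8) and the triangle inequality in $\ell^2$,

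$$\Big(\sum_{v\text{ clear}}(f(v)-g)^2\Big)^{1/2}\le\Big[(C\log w)^{1/2}+\sum_{k\ge0}\big(2M^3\,4^{k+1}8^{-k}R_0\big)^{1/2}\Big]D_{\rm top}^{1/2}.$$

The series converges, and (6) finishes the proof. ∎

**Removing the pins.** Lemma 5 says that few depleted vertices imply a large stiffness. Lemma 3 gives the converse at the price of adding pins. As in [11], the two combine into an induction. Put

$$\kappa=\frac n{8C_1\log w},\qquad\rho=2(n+1)^2e^{-\kappa a^2/16},\qquad\eta=9M^8w^7\rho^{1/9}.$$

Since $\log^2w/S$ is small and $w\ge S$, we have $\eta\le M^{-4}$.

**Proposition 6.** *Fix $G$ and a sparse set $P_0$ with exactly $2^K$ vertices. For every $P\supset P_0$:*

*(a) For every sparse $B$, $\;\mu_P(\text{all vertices of }B\text{ are depleted})\le\rho^{|B|}$.*

*(b) If $\{u_1,\dots,u_j\}$ and $\{v_1,\dots,v_j\}$ are sparse subsets of $P$ with $j$ elements each, then for every $p$*

$$\mathcal D_P(p)\ge\kappa\sum_{i=1}^j\big(p(u_i)-p(v_i)\big)^2 .$$

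*Proof.* We first show that (a) for $P$ implies (b) for $P$. A bad cube of level $k$ contains a binary tree with $2^k$ bad leaves. Choose a depleted vertex in the territory of each leaf. The chosen vertices form a sparse set with at least $2^k/9$ elements. A territory has at most $9M^2w^7$ vertices. A union bound over trees and choices, with (a), shows that the cube is bad with probability at most $\eta^{2^k}$.

A given active cube of level $0$ therefore fails to be clear with probability at most $M^3\sum_k\eta^{2^k}\le1/4$. So $u_i$ and $v_i$ are both clear with probability at least $1/2$. For any $f$ equal to $p$ on $P$, Lemma 5 gives

$$\sum_{i:\ u_i,v_i\text{ clear}}\big(p(u_i)-p(v_i)\big)^2\le\frac{4C_1\log w}n\,\mathcal E(f).$$

Minimizing over $f$ and taking expectations gives (b).

We prove (a) by downward induction on $|P|$. A pinned vertex is never depleted. This settles the case where all vertices are pinned, and lets us assume that $B$ is nonempty and disjoint from $P$. Then (a), and hence (b), holds for $P\cup B$.

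Suppose the gluing makes every vertex of $B$ depleted. For each $v\in B$, at least half of the outgoing edges on free circuits are red with probability at least $1/2$. These events are increasing in the independent colours. By the Harris inequality, with probability at least $2^{-|B|}$ we have $r_v\ge an/2$ for all $v\in B$.

Fix such values, and put $p_v=r_v/n$ on $B$ and $p=0$ on $P$. Pair the vertices of $B$ with distinct vertices of $P_0$, which is possible because $|B|\le2^K$. Then (b) gives $\mathcal D_{P\cup B}(p)\ge\kappa a^2|B|/4$. Apply (3) and sum over the at most $(n+1)^{|B|}$ choices of values. This gives (a) for $P$. ∎

## IV. Concentration Dependence of the Long Range Order

We now prove the Theorem. Terms $o(1)$ vanish as $L\to\infty$, uniformly in $G$ and $\beta$.

**Lower bound.** Fix $G$, and suppose first that $|W|\ge L^2/K$. Choose $s=2^K$ sites independently and uniformly from $W$, and let $P_0$ be the corresponding vertices at time $0$.

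A square of level $\lfloor K/2\rfloor$ has at most $M^{2-K}L^2$ sites. So two chosen sites lie in the same such square with probability at most $4^KKM^{2-K}=o(1)$. If this does not happen, $P_0$ has $s$ elements and is sparse, because $s\le4^k$ for $k\ge K/2$.

For such a $P_0$ and a function $p$ on it, put

$$V(p)=\frac1{s^2}\sum_{u,v\in P_0}(p_u-p_v)^2 .$$

Apply Proposition 6(b) with $P=P_0$, pairing $P_0$ with each of its cyclic shifts, and average. This gives $\mathcal D_{P_0}(p)\ge\kappa sV(p)$.

Now apply (3) with no pins and $B=P_0$. Put $V_0=12\log(n+1)/\kappa$ and $p_v=r_v/n$. Summing over the at most $(n+1)^s$ values of $p$ gives

$$\mu_\emptyset(V\ge V_0)\le(n+1)^{2s}e^{-\kappa sV_0/4}=(n+1)^{-s}.$$

This is a statement about the physical, unpinned law. Since $V\le1$, averaging over the choice of $P_0$ yields

$$\frac1{|W|^2}\sum_{x,y\in W}E_\emptyset(Y_x-Y_y)^2\le4S^2\big(V_0+o(1)\big).$$

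By the last statement of Lemma 3, $E_\emptyset Y_x^2=S(S+1)/3$. Also $E_\emptyset Y_xY_y\ge0$ for all occupied $x,y$. Therefore

$$\frac3{L^4}\sum_{x,y}E_\emptyset[Y_xY_y]\ge S(S+1)(1-6V_0)\frac{|W|^2}{L^4}-o(1).$$

The same inequality holds trivially when $|W|<L^2/K$.

By the choice of $w$, we have $V_0\le C\log S\,\log(S/\Delta)/S$. This is small when $C_0$ is large, since $\log(1/\Delta)\le\sqrt{S/C_0}$. Average over $G$, and use (2), Jensen's inequality and Lemma 4. Letting $\beta\to\infty$ and then $L\to\infty$ gives

$$\liminf_{L\to\infty}m_L^2\ge S(S+1)\,\theta^2\,(1-6V_0)(1-C/S)^2 .$$

This is the lower bound of the Theorem.

**Upper bound.** Rotation invariance and the Cauchy–Schwarz inequality give $|\langle S^z_xS^z_y\rangle|\le S(S+1)/3$. The correlation vanishes when $x$ and $y$ lie in different clusters.

Let $\theta_r$ be the probability that a site is joined to distance $r$ by an occupied path, with distance measured in the maximum norm. Two sites more than $2r$ apart are connected with probability at most $\theta_r^2$. Hence $\limsup_Lm_L^2\le S(S+1)\theta_r^2$, and $\theta_r\to\theta$ as $r\to\infty$. ∎

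## V. Summary and Discussion

We have proved long range order in the zero-field ground state of the diluted square-lattice antiferromagnet, with the order parameter studied in [1]. No concentration below the percolation threshold is disordered for all spins. As $S$ grows, the critical concentration approaches $\delta_p$ faster than any power of $1/S$, and the staggered magnetization divided by $S$ converges to the classical curve $\theta(\delta)$.

Two features of the model drive the proof. Pinning a spin costs a power of $2S+1$, while turning it against its surroundings costs $\exp(cS/\log w)$. Space and imaginary time together have three dimensions, which gives the factor $1/M$ gained at each level in (7). That factor is absent for a chain, where no order is expected.

The result falls short of the numerical picture of [2,3] in two respects. First, $C_0$ is very large, so the theorem says nothing about $S=1/2$ or the cuprates of [4]. Second, at fixed $S$ a window of width $e^{-c\sqrt S}$ below $\delta_p$ is left undecided. Closing it would require control of the long one-dimensional links of the near-critical cluster, which we have treated only by a union bound inside each block. Lemmas 1–3 hold for every spin and every bipartite graph, and may be useful for both questions.
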